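\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Span}{\operatorname{span}}

\theoremstyle{definition}
\newtheorem{Def}{Definition}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}

\theoremstyle{remark}
\newtheorem{Rems}{Remarks}

\title{On transitive triples of subspaces of an arbitrary separable Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

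\maketitle

\begin{abstract}
Given two closed subspaces of a separable infinite-dimensional Banach space, we determine when
there is a third one such that only the scalar operators leave all three invariant.
For the ranges of two orthogonal projections $P$ and $Q$, this happens exactly when $(P-Q)^2$ is injective
and not invertible. In particular, Hilbert space carries a transitive lattice with five elements, which settles
a problem going back to Halmos. We also realize every unital weak$^*$-closed operator algebra on a separable Hilbert space by three
subspaces, and we determine the quivers that have an infinite-dimensional indecomposable Hilbert representation.
\end{abstract}

\section{Introduction}

Throughout, $\K$ is $\R$ or $\C$, $X$ is a separable infinite-dimensional Banach space over $\K$, and
$H$ is a separable infinite-dimensional complex Hilbert space. Operators are linear and bounded.
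Subspaces are closed; when closedness is not required, we speak of linear manifolds.
Lattices of subspaces always contain $\{0\}$ and the whole space.

\begin{Def}
For a family $\calF$ of linear manifolds, $\Alg \calF$ is the algebra of all operators that leave every member of $\calF$
invariant. The family is \textbf{transitive} when $\Alg\calF$ consists of the scalar operators, and \textbf{indecomposable}
when the only idempotents of $\Alg\calF$ are $0$ and $I$.
\end{Def}

Our aim is to find how small a transitive family can be. Halmos \cite{Halmos} gave a transitive lattice
with seven elements in $H$, and Harrison, Radjavi and Rosenthal \cite{HRR} gave one with six.
Four elements are too few. This leaves the case of five, that is, the existence of a transitive triple of subspaces.
Hadwin, Longstaff and Rosenthal \cite{HLR} obtained a five-element example made of non-closed linear manifolds, and
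connected the problem with pairs of dense operator ranges; see also the survey \cite{Longstaff1}.
Enomoto and Watatani \cite{EW1} recorded the problem as open, together with the weaker question of whether $H$ has
an indecomposable triple of subspaces. We know of no earlier answer to either question.

\begin{Def}
A pair $(M_1,M_2)$ of subspaces of $X$ is \textbf{proper} when $M_1\cap M_2=\{0\}$ and $M_1+M_2$ is dense in $X$ but different from $X$.
A \textbf{double triangle} is a triple of subspaces any two of which have zero intersection and dense sum.
\end{Def}

\noindent Both questions have a positive answer, and two of the three subspaces can be prescribed:

\begin{theo}\label{completion}
Let $M_1$ and $M_2$ be subspaces of $X$. There is a subspace $M_3$ such that $(M_1,M_2,M_3)$ is transitive iff
the pair $(M_1,M_2)$ is proper.
\end{theo}

\begin{theo}\label{five}
The smallest transitive lattices of subspaces of $X$ have five elements.
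The smallest indecomposable families of subspaces of $H$ have three members.
\end{theo}

\noindent In Hilbert space the criterion is a spectral one, and transitivity is the typical behavior:

\begin{theo}\label{generic}
Let $P_1$ and $P_2$ be orthogonal projections of $H$. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item The operator $(P_1-P_2)^2$ is injective and not invertible.
\item The triple $(\im P_1,\im P_2,\im P_3)$ is transitive for some orthogonal projection $P_3$.
\item The projections $P_3$ as in (ii) form a dense $G_\delta$ subset of the space of orthogonal projections of $H$, with the strong operator topology.
\end{enumerate}
\end{theo}

\noindent In finite dimension, there are only finitely many indecomposable triples up to isomorphism. The next two theorems
show that, in $H$, triples are as complicated as arbitrary countable families.

\begin{theo}\label{realization}
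Let $(M_1,M_2)$ be a proper pair in $H$, let $K$ be a non-zero separable Hilbert space, and let $\calA$ be a weak$^*$-closed algebra of operators on $K$
that contains $I$. Then there is a subspace $M$ of $H\otimes K$ such that $(M_1\otimes K,M_2\otimes K,M)$ is a double triangle and
$$\Alg(M_1\otimes K,M_2\otimes K,M)=\{I\otimes B : B\in\calA\}.$$
\end{theo}

\begin{theo}\label{embedding}
Let $(M_1,M_2)$ be a proper pair in $H$. To every sequence $\calL=(L_j)_{j\geq 1}$ of subspaces of a Hilbert space $K$, one can attach
a subspace $M(\calL)$ of $H\otimes K$ so that, for any two such data $(K,\calL)$ and $(K',\calL')$ and any operator $A:H\otimes K\to H\otimes K'$,
the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $A$ maps $M_1\otimes K$, $M_2\otimes K$ and $M(\calL)$ into $M_1\otimes K'$, $M_2\otimes K'$ and $M(\calL')$, respectively.
\item $A=I\otimes B$ for an operator $B:K\to K'$ such that $BL_j\subset L'_j$ for all $j$.
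\end{enumerate}
\end{theo}

\noindent An \textbf{operator range} in $H$ is the range of an operator on $H$. Longstaff \cite{Longstaff2} found a transitive family of five
dense operator ranges. Two are enough:

\begin{theo}\label{ranges}
Let $R\neq H$ be a dense operator range in $H$. The compact operators $D$ such that $(R,\im D)$ is transitive form a dense $G_\delta$ subset of the Banach space
of compact operators on $H$. Each of them has dense range.
\end{theo}

\begin{Def}
A \textbf{Hilbert representation} of a quiver consists of a separable complex Hilbert space $H_v$ for each vertex $v$, and an operator $f_\alpha:H_s\to H_t$ for each
arrow $\alpha:s\to t$. An endomorphism is a family $(T_v)$ of operators such that $T_tf_\alpha=f_\alpha T_s$ for each $\alpha:s\to t$.
A non-zero representation is transitive when its endomorphisms are the scalar multiples of the identity,
and indecomposable when its idempotent endomorphisms are $0$ and the identity.
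\end{Def}

Enomoto and Watatani \cite{EW2} built infinite-dimensional indecomposable representations of all quivers that contain an extended Dynkin diagram,
and left open the case of Dynkin quivers. In \cite{EW3}, they decided which extended Dynkin quivers have infinite-dimensional transitive representations.
Our last theorem covers all quivers. An isolated vertex counts as an oriented path, and a single loop as an oriented cycle.

\begin{theo}\label{quivers}
Let $\Gamma$ be a finite connected quiver.
\begin{enumerate}[(i)]
\item $\Gamma$ has an infinite-dimensional indecomposable Hilbert representation iff it is not an oriented path.
\item $\Gamma$ has an infinite-dimensional transitive Hilbert representation iff it is neither an oriented path nor an oriented cycle.
\end{enumerate}
\end{theo}

\begin{Rems}
\begin{enumerate}[(i)]
\item The algebra of a family of subspaces of a Hilbert space is always unital and weak$^*$-closed, so Theorem \ref{realization} has the widest possible scope.
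It applies for instance to $H^\infty$ and to every von Neumann algebra on $K$.
\item Separability cannot be dropped. Three projections on a non-separable Hilbert space have a non-zero separable reducing subspace, so their ranges form a decomposable triple.
\item The quiver $\bullet\to\bullet\leftarrow\bullet$ has infinite-dimensional indecomposable representations, whereas $\bullet\to\bullet\to\bullet$ has none.
Thus, unlike in Gabriel's theorem, the answer depends on the orientation.
\end{enumerate}
\end{Rems}

De Seguins Pazzis \cite{dSP} studies linear combinations of two idempotent matrices $P$ and $Q$.
He uses the classical fact that $(P-Q)^2$ commutes with $P$ and $Q$ to separate a regular case, where a $2\times 2$ block form is available, from the cases where this
central element degenerates. We use the same fact for Corollary \ref{two}, and in Hilbert space our cases can be described in similar terms. If $(P-Q)^2$ is invertible, there are
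invariant operators of rank at most two. If it has a kernel, there are invariant operators of rank one. The remaining case does not occur for matrices.
There, $\im P+\im Q$ has infinite codimension, so a third subspace can be made to meet it in a single line, and this line pins down a prescribed vector.
Baire's theorem then allows us to pin down all vectors at once.

Category arguments are a familiar tool in operator theory (see \cite{EM}).
Prescribing an endomorphism algebra by tensoring with a rigid system is a standard device in algebra (see \cite{Brenner}).

\vskip 3mm
\noindent After some notation in section 2, the argument runs as follows:
\begin{enumerate}[(i)]
\item In section 3, we read properness on $(P_1-P_2)^2$ and state a reduction principle.
\item In section 4, we rule out the pairs that are not proper.
\item In section 5, we state two key propositions on proper pairs and derive Theorems \ref{completion} to \ref{embedding} from them.
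\item Section 6 contains the proofs of Theorems \ref{ranges} and \ref{quivers}.
\item The key propositions are proved in section 7.
\end{enumerate}

\section{Additional notations and standard facts}

For $x\in X$ and $f\in X^*$, we write $f(\cdot)x$ for the operator $u\mapsto f(u)x$. It leaves a linear manifold $M$ invariant as soon as
$x\in M$ or $f$ vanishes on $M$. The orthogonal projection onto a subspace $M$ of $H$ is written $P_M$.

We denote by $\calP$ the set of orthogonal projections of $H$, with the strong operator topology.
Given an orthonormal basis $(e_n)$, this topology comes from the complete metric $\sum_n 2^{-n}\|(P-Q)e_n\|$. The set
$$\calN:=\{(P,Q)\in\calP^2 : QP=P\}$$
of nested pairs is closed in $\calP^2$, hence completely metrizable too. We will use the following standard facts.

\begin{enumerate}[(F1)]
\item If the range of an operator between Banach spaces has finite codimension, it is closed.
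Hence $M_1+M_2$ has infinite codimension when $(M_1,M_2)$ is proper, and so has every dense operator range other than $H$.
\item Let $R$ be a linear manifold of infinite codimension and $Z$ be a subspace of finite codimension. Any vectors $v_1,\dots,v_n$ can be made
linearly independent modulo $R$ by adding to them arbitrarily small vectors of $Z$. (Once $v_1,\dots,v_{k-1}$ are treated, add to $v_k$ a small vector
of $Z$ that lies outside $R+\Span(v_1,\dots,v_k)$.)
\item If $Ax\in\K x$ for all $x$ in a dense subset of a subspace $M$, then $A$ acts as a scalar on $M$. (The property passes to limits, because eigenvalues are bounded by $\|A\|$.)
\item Every sequence of contractions of $H$ has a subsequence that converges to a contraction in the weak operator topology.
\item The orthogonal projection onto the span of a finite linearly independent family depends norm-continuously on that family.
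\item (Douglas \cite{Douglas}.) For operators $S,T$ on $H$, one has $\im S\subset\im T$ iff $S=TU$ for some operator $U$. Moreover $\im T=\im (TT^*)^{1/2}$.
\end{enumerate}

\noindent Note also that both members of a proper pair are infinite-dimensional, since the sum of a subspace and a finite-dimensional one is closed.

\section{Reducing the problem}

The next lemma collects classical properties of the central element. The inversion formula in its proof is Buckholtz's \cite{Buckholtz}.

\begin{lemme}\label{central}
Let $M_1,M_2$ be subspaces of $H$, with orthogonal projections $P_1,P_2$, and set $C:=(P_1-P_2)^2$.
\begin{enumerate}[(i)]
\item $C$ commutes with $P_1$ and $P_2$.
\item $C$ is injective iff $M_1\cap M_2=\{0\}$ and $M_1+M_2$ is dense.
\item $C$ is invertible iff $M_1\cap M_2=\{0\}$ and $M_1+M_2=H$.
\end{enumerate}
Consequently, $(M_1,M_2)$ is proper iff $C$ is injective and not invertible.
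\end{lemme}

\begin{proof}
Both $P_1C$ and $CP_1$ equal $P_1-P_1P_2P_1$, and (i) follows by symmetry.

If $P_1u=P_2u$, then $P_1u\in M_1\cap M_2$ and $u-P_1u\in M_1^\perp\cap M_2^\perp$. Hence
$$\Ker C=\Ker(P_1-P_2)=(M_1\cap M_2)\oplus(M_1+M_2)^\perp,$$
which gives (ii).

If $C$ is invertible, then $H=\im(P_1-P_2)\subset M_1+M_2$, and the sum is direct by (ii).
Conversely, suppose that $H$ is the direct sum of $M_1$ and $M_2$, and let $E$ be the idempotent with range $M_1$ and kernel $M_2$.
From $P_1E=E$, $EP_1=P_1$, $EP_2=0$ and $P_2(E-I)=E-I$, we get
$(P_1-P_2)(E+E^*-I)=I$. Since $P_1-P_2$ is selfadjoint, it is invertible.
\end{proof}

\begin{cor}\label{two}
No pair of subspaces of $H$ is indecomposable.
\end{cor}

\begin{proof}
If $C$ is not scalar, it has a non-trivial spectral projection, which commutes with $P_1$ and $P_2$.
If $C$ is scalar, the identity $P_2P_1=P_1+P_2-P_1P_2-C$ shows that $\Span(I,P_1,P_2,P_1P_2)$ is an algebra.
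The orbit of a non-zero vector under this algebra is then a non-zero finite-dimensional subspace that reduces $P_1$ and $P_2$.
\end{proof}

\begin{prop}[Reduction principle]\label{reduction}
Let $(M_1,M_2)$ be a proper pair in $X$. An operator that acts as a scalar on $M_1$ and as a scalar on $M_2$ is a scalar operator.
\end{prop}

\begin{proof}
Let $A$ act as $\lambda_i$ on $M_i$. If $\lambda_1\neq\lambda_2$, the operator $(\lambda_1-\lambda_2)^{-1}(A-\lambda_2I)$
maps $x_1+x_2$ to $x_1$ for all $x_1\in M_1$ and $x_2\in M_2$. The sum map $M_1\times M_2\to X$ is then bounded below, so its range is closed, contrary to
properness. Hence $\lambda_1=\lambda_2$, and $A=\lambda_1I$ because $M_1+M_2$ is dense.
\end{proof}

\section{When the pair is not proper}

The operators used here are well known; see \cite{LL} for a study of the finite rank operators that leave a double triangle invariant.

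\begin{prop}\label{necessary}
No pair of subspaces of $X$ is transitive. In a transitive triple of subspaces of $X$, any two members form a proper pair.
In particular, such a triple is a double triangle.
\end{prop}

\begin{proof}
Given $M_1$ and $M_2$, choose $x\neq 0$ in $M_1$ (any $x\neq0$ if $M_1=\{0\}$) and $f\neq 0$ vanishing on $M_2$ (any $f\neq 0$ if $M_2=X$).
Then $f(\cdot)x$ is a non-scalar element of $\Alg(M_1,M_2)$.

Let now $(M_1,M_2,M_3)$ be transitive. By the first point, $M_3$ is neither $\{0\}$ nor $X$. Fix a non-zero $m\in M_3$ and a non-zero $g\in X^*$ that vanishes on $M_3$.
In each of the following cases, we exhibit a non-zero operator of finite rank in $\Alg(M_1,M_2,M_3)$, which is a contradiction.
\begin{itemize}
\item If $M_1\cap M_2$ contains a vector $x\neq 0$, take $g(\cdot)x$.
\item If some $f\neq 0$ vanishes on $M_1+M_2$, take $f(\cdot)m$.
\item Suppose that $X$ is the direct sum of $M_1$ and $M_2$, with associated idempotents $E_1$ and $E_2$. Set $m_i:=E_im$. By the first case and symmetry, $M_3$ meets
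$M_1$ and $M_2$ trivially, so $m_1$ and $m_2$ are non-zero. The block-diagonal operator
$$A:u\mapsto g(E_1u)\,m_1-g(E_2u)\,m_2$$
is thus non-zero, and it leaves $M_1$ and $M_2$ invariant. For $u\in M_3$, we have $g(E_2u)=-g(E_1u)$, hence $Au=g(E_1u)\,m\in M_3$.
\end{itemize}
Therefore $(M_1,M_2)$ is proper, and so are the other two pairs by symmetry.
\end{proof}

\section{When the pair is proper}

\begin{Def}
Let $(M_1,M_2)$ be a proper pair in $H$. We say that $(P,Q)\in\calN$ is \textbf{rigid} when every $A\in\Alg(M_1,M_2)$ that maps $\im P$ into $\im Q$ is scalar.
\end{Def}

\noindent If $(P,Q)$ is rigid, then $(M_1,M_2,M)$ is transitive for every subspace $M$ that lies between $\im P$ and $\im Q$.
Here are the two key results.

\begin{prop}\label{keyH}
Let $(M_1,M_2)$ be a proper pair in $H$.
\begin{enumerate}[(i)]
\item The projections $P$ such that $(P,P)$ is rigid form a dense $G_\delta$ subset of $\calP$.
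\item There is a rigid pair $(P,Q)$ such that $Q-P$ has infinite rank.
\end{enumerate}
\end{prop}

\begin{prop}\label{keyX}
Every proper pair of subspaces of $X$ can be completed into a transitive triple.
\end{prop}

\noindent We postpone their proofs to section 7. Theorem \ref{completion} is the conjunction of Propositions \ref{necessary} and \ref{keyX}.
Theorem \ref{generic} follows from Lemma \ref{central}, Proposition \ref{necessary} and Proposition \ref{keyH}.(i).

\begin{proof}[Proof of Theorem \ref{five}]
The lower bounds come from Proposition \ref{necessary} and Corollary \ref{two}. A transitive triple is indecomposable, and, being a double triangle,
it forms a five-element lattice with $\{0\}$ and $X$. By Theorem \ref{completion}, it only remains to find a proper pair in $X$.

By Markushevich's theorem \cite[\S 1.f]{LT}, there is a biorthogonal system $(e_n,e_n^*)_{n\geq1}$ such that the $e_n$ are unit vectors with dense span and the $e_n^*$ separate the points of $X$.
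Set
$$M_1:=\overline{\Span}\{e_{2n} : n\geq 1\}\quad\text{and}\quad M_2:=\overline{\Span}\{e_{2n}+n^{-1}e_{2n-1} : n\geq 1\}.$$
Their sum is dense. On $M_1$ we have $e_{2n-1}^*=0$, and on $M_2$ we have $e_{2n}^*=n\,e_{2n-1}^*$, so $M_1\cap M_2=\{0\}$.
The sum map $M_1\times M_2\to X$ is thus injective. It is clearly not bounded below, so it is not onto.
\end{proof}

For Theorems \ref{realization} and \ref{embedding}, fix a rigid pair $(P,Q)$ such that $G:=\im(Q-P)$ is infinite-dimensional.
Given a Hilbert space $K$ and a subspace $W$ of $G\otimes K$, we consider the triple
$$\Phi(W):=\bigl(M_1\otimes K,\;M_2\otimes K,\;(\im P\otimes K)\oplus W\bigr)$$
of subspaces of $H\otimes K$.

\begin{lemme}\label{tensor}
The triple $\Phi(W)$ is a double triangle. Given subspaces $W\subset G\otimes K$ and $W'\subset G\otimes K'$, the operators that map each member of $\Phi(W)$ into the
corresponding member of $\Phi(W')$ are the operators $I\otimes B$, where $B:K\to K'$ satisfies $(I\otimes B)W\subset W'$.
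\end{lemme}

\begin{proof}
The triples $(M_1,M_2,\im P)$ and $(M_1,M_2,\im Q)$ are transitive, hence they are double triangles.
Tensoring with $K$ preserves zero intersections and dense sums. As the third member of $\Phi(W)$ lies between $\im P\otimes K$ and $\im Q\otimes K$, the first claim follows.

Let $A$ map each member of $\Phi(W)$ into the corresponding member of $\Phi(W')$. For $u\in K$ and $u'\in K'$, define an operator $A_{u,u'}$ on $H$ by
$$\langle A_{u,u'}x,y\rangle=\langle A(x\otimes u),y\otimes u'\rangle.$$
It leaves $M_1$ and $M_2$ invariant. It maps $\im P$ into $\im Q$, because $A$ maps $\im P\otimes K$ into $\im Q\otimes K'$.
By rigidity, $A_{u,u'}=b(u,u')I$ for a scalar $b(u,u')$. The form $b$ is sesquilinear and bounded, so $b(u,u')=\langle Bu,u'\rangle$ for some operator $B$, and $A=I\otimes B$.
Finally, $AW$ lies both in $G\otimes K'$ and in $(\im P\otimes K')\oplus W'$, hence in $W'$. The converse is immediate.
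\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Choose an orthonormal basis $(g_j)_{j\geq 1}$ of $G$. Let $M(\calL)$ be the third member of $\Phi(W)$ for $W:=\bigoplus_j\, g_j\otimes L_j$, and apply Lemma \ref{tensor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realization}]
The predual of the algebra of all operators on $K$ is separable. Hence $\calA$ is the common kernel of a sequence $(\rho_j)_{j\geq1}$ of weak$^*$-continuous linear forms.
Split $G=\bigoplus_jG_j$, where each $G_j$ is infinite-dimensional. Every $\rho_j$ can be written
$$\rho_j(B)=\langle (I\otimes B)\xi_j,\eta_j\rangle\quad\text{with }\xi_j,\eta_j\in G_j\otimes K.$$
Let $W_j$ be the closure of $\{(I\otimes B)\xi_j : B\in\calA\}$. This subspace of $G_j\otimes K$ contains $\xi_j$, is orthogonal to $\eta_j$, and is invariant under $I\otimes B$ for all $B\in\calA$.
Set $W:=\bigoplus_jW_j$. If $I\otimes B$ leaves $W$ invariant, it leaves each $W_j=W\cap(G_j\otimes K)$ invariant, so $\rho_j(B)=0$ for all $j$.
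Thus $(I\otimes B)W\subset W$ iff $B\in\calA$, and Lemma \ref{tensor} completes the proof.
\end{proof}

\section{Operator ranges vs representations of quivers}

\begin{proof}[Proof of Theorem \ref{ranges}]
Write $R=\im D_1$. For a non-zero $x\in R$, a vector $y\perp x$ and an integer $r\geq 1$, let $F(x,y,r)$ be the set of compact operators $D$ for which there are
contractions $A,A_1,A_2$ such that
$$AD_1=D_1A_1,\qquad AD=DA_2\qquad\text{and}\qquad|\langle Ax,y\rangle|\geq 1/r.$$
By (F4), this set is norm-closed.

Let us show that it has empty interior. Every compact operator is a limit of operators $D=\sum_{k=1}^n\langle\cdot,b_k\rangle a_k$, and by (F1) and (F2) we may take the $a_k$
linearly independent modulo $R$. Choose a unit vector $z$ orthogonal to the $b_k$, and set $D':=D+\delta\,\langle\cdot,z\rangle x$ with $\delta>0$ small. Then
$$x\in\im D'\subset\Span(a_1,\dots,a_n,x),$$
so $R\cap\im D'=\C x$. Any operator that leaves $R$ and $\im D'$ invariant therefore maps $x$ into $\C x$. Hence $D'\notin F(x,y,r)$.

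Let $x$ run over a countable dense subset of $R\smallsetminus\{0\}$ and, for each $x$, let $y$ run over a countable dense subset of $x^\perp$.
By (F6) and (F3), the pair $(R,\im D)$ is transitive iff $D$ belongs to none of the sets $F(x,y,r)$. Baire's theorem gives the first claim.
Finally, if a non-zero $f\in H^*$ vanishes on $\im D$, then $f(\cdot)x\in\Alg(R,\im D)$ for all $x\in R$, and the pair is not transitive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quivers}]
By Theorem \ref{ranges} and (F6), there are injective positive operators $D_1$ and $D_2$ on $H$ such that $(\im D_1,\im D_2)$ is transitive.
\begin{itemize}
\item Suppose that two distinct arrows $\alpha:s\to v$ and $\beta:s'\to v$ have the same target; the vertices $s,s',v$ need not be distinct.
Put $H$ at these vertices and $\{0\}$ elsewhere. Put $D_1$ on $\alpha$, $D_2$ on $\beta$, and $0$ on the other arrows.
An endomorphism satisfies $T_vD_1=D_1T_s$ and $T_vD_2=D_2T_{s'}$. Hence $T_v$ leaves both ranges invariant, so $T_v=\lambda I$, and then $T_s=T_{s'}=\lambda I$ by injectivity.
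This representation is transitive, and thus indecomposable.
\item If two distinct arrows have the same source, apply the above to the opposite quiver and take adjoints.
\end{itemize}
In the remaining case, $\Gamma$ is an oriented path or an oriented cycle, say with $n$ vertices. We treat it for completeness (for cycles, see also \cite{EW2,EW3}).

Consider first a non-zero representation in which every composite of $n$ consecutive arrows vanishes. This hypothesis is automatic if $\Gamma$ is a path.
Choose a longest path $v_0\to\cdots\to v_l$ whose composite $f$ is non-zero, where $f$ is the identity of $H_{v_0}$ if $l=0$. As $l<n$, its vertices are distinct.
Choose $x\in H_{v_0}$ and $\varphi\in H_{v_l}^*$ with $\varphi(fx)=1$. Let $x_k$ be the image of $x$ in $H_{v_k}$, and $\varphi_k$ be the pull-back of $\varphi$ to $H_{v_k}$.
Set $E_{v_k}:=\varphi_k(\cdot)x_k$, and $E_v:=0$ at the other vertices. These operators are idempotent, and they satisfy the endomorphism relation for the arrows of the chosen path.
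Any other arrow $\alpha$ can only leave this path at $v_l$, and then $f_\alpha x_l=0$ by maximality. It can only enter it at $v_0$, and then $\varphi_0\circ f_\alpha=0$.
Thus $(E_v)$ is a non-zero idempotent endomorphism of finite rank. If the representation is indecomposable, it is therefore finite-dimensional. This settles the case of paths.

Let now $\Gamma$ be a cycle. In any representation, the composites of the $n$ arrows, based at the various vertices, form an endomorphism.
In a transitive representation, this endomorphism is a scalar $\lambda$.
If $\lambda=0$, the previous paragraph applies. Otherwise all the $f_\alpha$ are invertible and every operator on one of the spaces extends to an endomorphism, so all the spaces have dimension $1$.
Finally, put $\ell^2$ at each vertex, the unilateral shift on one arrow, and the identity on the others. The endomorphism algebra is isomorphic to the commutant $H^\infty$ of the shift,
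whose only idempotents are $0$ and $1$. This representation is thus indecomposable.
\end{proof}

\section{Proofs of Propositions \ref{keyH} and \ref{keyX}}

In this section, $(M_1,M_2)$ is a proper pair, $R:=M_1+M_2$ and $\calA:=\Alg(M_1,M_2)$.

\subsection{The case of a Hilbert space}

\begin{lemme}[Pinning lemma]\label{pinning}
Let $x\in M_1$ and $w\in M_2$ be non-zero, let $\delta>0$, and set $m:=w+\delta x$. Let $N'$ be a subspace such that $N'\cap R=\{0\}$.
If $A\in\calA$ satisfies $Am\in N'+\C m$, then $Ax\in\C x$.
\end{lemme}

\begin{proof}
Since $A$ leaves $R$ invariant, $Am$ belongs to $(N'+\C m)\cap R=\C m$. Write $Am=\lambda m$. Then
$\delta\,(Ax-\lambda x)=\lambda w-Aw$, and this vector lies in $M_1\cap M_2=\{0\}$.
\end{proof}

\noindent The vector $x$ in this lemma is arbitrary, and yet the line $\C m$ can be chosen almost orthogonal to any finite set of vectors.
The strong operator topology hardly detects the addition of such a line.

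Given a non-zero $x\in M_1\cup M_2$, a vector $y\perp x$ and an integer $r\geq1$, let $F(x,y,r)$ be the set of pairs $(P,Q)\in\calN$ for which there is a contraction $A\in\calA$ such that
$$(I-Q)AP=0\qquad\text{and}\qquad|\langle Ax,y\rangle|\geq 1/r.$$

\begin{lemme}\label{nowhere}
The set $F(x,y,r)$ is closed and has empty interior in $\calN$. The set of all $P$ such that $(P,P)\in F(x,y,r)$ is closed and has empty interior in $\calP$.
\end{lemme}

\begin{proof}
Let $(P_n,Q_n)\in F(x,y,r)$ converge to $(P,Q)$, and let $A_n$ be corresponding contractions. By (F4), we may assume that $A_n$ converges weakly to a contraction $A$.
Then $A\in\calA$ and $|\langle Ax,y\rangle|\geq1/r$. For all $u,v\in H$, the sequences $(P_nu)$ and $((I-Q_n)v)$ converge in norm, hence
$$\langle APu,(I-Q)v\rangle=\lim_n\,\langle A_nP_nu,(I-Q_n)v\rangle=0.$$
Thus $(P,Q)\in F(x,y,r)$, and both sets are closed.

By symmetry, we now assume that $x\in M_1$. Let $(P,Q)\in\calN$ and $u_1,\dots,u_s\in H$.
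We will reach a pair outside $F(x,y,r)$ in three steps, which change the vectors $Pu_j$ and $Qu_j$ as little as we wish.
\begin{enumerate}[(a)]
\item Set $N:=\Span(Pu_1,\dots,Pu_s)$ and $N':=N+\Span(Qu_1,\dots,Qu_s)$. Then $P_Nu_j=Pu_j$ and $P_{N'}u_j=Qu_j$ for all $j$.
\item Extend a basis of $N$ to a basis of $N'$. By (F1) and (F2), an arbitrarily small perturbation makes this basis linearly independent modulo $R$.
We keep the names $N\subset N'$ for the perturbed spans, so that $N'\cap R=\{0\}$. By (F5), their projections have moved little in norm.
\item As $M_2$ is infinite-dimensional, it contains a unit vector $w$ orthogonal to $N'$ and to all the $u_j$. Set $m:=w+\delta x$ with $\delta>0$, and
$$\widetilde P:=P_{N+\C m},\qquad\widetilde Q:=P_{N'+\C m}.$$
When $\delta\to 0$, these projections converge in norm to $P_N+P_{\C w}$ and $P_{N'}+P_{\C w}$, by (F5). Hence $\widetilde Pu_j\to P_Nu_j$ and $\widetilde Qu_j\to P_{N'}u_j$.
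\end{enumerate}
If $A\in\calA$ satisfies $(I-\widetilde Q)A\widetilde P=0$, then $Am\in N'+\C m$, so $\langle Ax,y\rangle=0$ by Lemma \ref{pinning}.
Thus $(\widetilde P,\widetilde Q)\notin F(x,y,r)$. If $P=Q$, then $N=N'$ at each step and $\widetilde P=\widetilde Q$, which proves the second statement as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyH}]
Let $x$ run over countable dense subsets of $M_1\smallsetminus\{0\}$ and of $M_2\smallsetminus\{0\}$. For each $x$, let $y$ run over a countable dense subset of $x^\perp$.
A rigid pair belongs to none of the sets $F(x,y,r)$. Conversely, suppose that $(P,Q)$ belongs to none of them, and let $A\in\calA$ map $\im P$ into $\im Q$.
After scaling, $A$ is a contraction, so $Ax\in\C x$ for all the chosen vectors $x$. By (F3) and Proposition \ref{reduction}, $A$ is scalar. Hence $(P,Q)$ is rigid.

Lemma \ref{nowhere} and Baire's theorem now give (i), and they show that the rigid pairs form a dense $G_\delta$ subset of $\calN$.
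For $n\geq 1$, the set of pairs such that $Q-P$ has rank at least $n$ is open in $\calN$, because linear independence of $n$ vectors $(Q-P)z_1,\dots,(Q-P)z_n$ is an open condition.
It is also dense: after step (a), add to $N'$ an $n$-dimensional space orthogonal to $N'$ and to the $u_j$. A further application of Baire's theorem gives (ii).
\end{proof}

\subsection{The general case}

Neither orthogonal projections nor weak compactness are available in $X$. We will instead construct $M_3$ together with linear forms that vanish on it.

Let $S$ be the closure of the sum of the closed unit balls of $M_1$ and $M_2$, and set $\widetilde R:=\bigcup_{t>0}tS$.
Since $S$ is absolutely convex, $\widetilde R$ is a linear manifold, and it contains $R$.

\begin{lemme}\label{extension}
\begin{enumerate}[(i)]
\item $\widetilde R$ has infinite codimension in $X$.
\item Let $N$ be a finite-dimensional subspace such that $N\cap\widetilde R=\{0\}$, and let $\eta>0$.
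Then every linear form on $N$ extends to some $h\in X^*$ such that $|h|\leq\eta$ on $S$.
\end{enumerate}
\end{lemme}

\begin{proof}
Suppose that $X=\widetilde R+F$, where $F$ is finite-dimensional, with closed unit ball $B_F$. The set $S+B_F$ is closed, absolutely convex and absorbing, hence it is a neighborhood of $0$ by Baire's theorem.
It is the closure of the image of the unit ball (for the maximum norm) under the sum map $M_1\times M_2\times F\to X$.
By the lemma underlying the open mapping theorem, this map is onto. Then $R$ has finite codimension, which contradicts (F1).

For (ii), let $\Lambda$ be the set of all $h\in X^*$ such that $|h|\leq\eta$ on $S$. The restrictions to $N$ of its elements form a convex subset of $N^*$.
If this subset is not $N^*$, it lies in a half-space: there are $t>0$ and a non-zero $u\in N$ such that $\operatorname{Re}h(u)\leq t$ for all $h\in\Lambda$.
The bipolar theorem then yields $u\in(t/\eta)\,S\subset\widetilde R$, a contradiction.
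\end{proof}

Let $\Omega$ be the set of all sequences $\omega=(v_k,\varphi_k)_{k\geq1}$ in $X\times X^*$ such that $\varphi_l(v_k)=0$ for all $k$ and $l$.
It is a non-empty closed subset of a countable product of Banach spaces, so it is completely metrizable.
Given $x\in X$, $f\in X^*$ and $\varepsilon>0$, let $U(x,f,\varepsilon)$ be the set of all $\omega\in\Omega$ such that, for some $k$,
$$\sup\bigl\{\,|f(Ax)-\varphi_k(Av_k)| : A\in\calA,\ \|A\|\leq1\bigr\}<\varepsilon.$$
The left-hand side is a continuous function of $(v_k,\varphi_k)$, hence $U(x,f,\varepsilon)$ is open.

\begin{lemme}\label{dense}
If $x\in M_1$ is non-zero and $f$ vanishes on $M_2+\K x$, then $U(x,f,\varepsilon)$ is dense in $\Omega$.
\end{lemme}

\begin{proof}
Let $\omega\in\Omega$ and $n\geq1$. We must find an element of $U(x,f,\varepsilon)$ whose first $n$ terms are as close as we wish to those of $\omega$.
Set $Z:=\bigcap_{k\leq n}\Ker\varphi_k$. By (F2) and Lemma \ref{extension}.(i), we can add small vectors of $Z$ to $v_1,\dots,v_n$ so as to obtain vectors $v'_1,\dots,v'_n$ that are linearly independent modulo $\widetilde R$.
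Their span $N$ is still included in $Z$.

Choose a non-zero $w\in M_2\cap Z$. Since $N\cap R=\{0\}$ and $M_1\cap M_2=\{0\}$, we have $w\notin N+\K x$. Choose $g\in X^*$ that vanishes on $N+\K x$ and satisfies $g(w)=1$. For $\delta>0$, set
$$m:=w+\delta x\qquad\text{and}\qquad\varphi'_k:=\varphi_k-\delta\,\varphi_k(x)\,g\quad(k\leq n).$$
Then $g(m)=1$, and each $\varphi_k'$ vanishes on $N+\K m$. We fix $\delta$ small enough for each $\varphi'_k$ to be close to $\varphi_k$, and we set $c:=\|w\|+\delta\|x\|$.

Let $\eta>0$. By Lemma \ref{extension}.(ii), there is $h\in X^*$ that agrees with $f$ on $N$ and satisfies $|h|\leq\eta$ on $S$. Since $f(m)=0$, the linear form
$$\psi:=\delta^{-1}\bigl(f-h+h(m)\,g\bigr)$$
vanishes on $N+\K m$. Let $A\in\calA$ be a contraction. As $Aw\in M_2$, we have $f(Am)=\delta f(Ax)$. Moreover $m$ and $Am$ belong to $c\,S$, and $\|Am\|\leq c$. Therefore
$$|f(Ax)-\psi(Am)|=\delta^{-1}\,|h(Am)-h(m)\,g(Am)|\leq\delta^{-1}c\,\eta\,(1+c\,\|g\|).$$
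We choose $\eta$ so that this bound is less than $\varepsilon$. The sequence
$$(v'_1,\varphi'_1),\dots,(v'_n,\varphi'_n),(m,\psi),(0,0),(0,0),\dots$$
then belongs to $U(x,f,\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyX}]
Let $x$ run over a countable dense subset of $M_1\smallsetminus\{0\}$. For each $x$, the manifold $M_2+\K x$ is closed and $X$ is separable, so there is
a countable family of forms $f\in X^*$ whose common kernel is $M_2+\K x$. Make similar choices with $M_1$ and $M_2$ exchanged.
By Lemma \ref{dense} and Baire's theorem, some $\omega=(v_k,\varphi_k)_{k\geq1}$ belongs to $U(x,f,1/r)$ for all the chosen pairs $(x,f)$ and all integers $r\geq1$.
Let $M_3$ be the closed span of the vectors $v_k$.

Let $A\in\Alg(M_1,M_2,M_3)$ be a contraction. Every $\varphi_k$ vanishes on $M_3$, so $\varphi_k(Av_k)=0$ for all $k$. It follows that $f(Ax)=0$ for all the chosen pairs $(x,f)$.
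For each chosen $x\in M_1$, we deduce that
$$Ax\in M_1\cap(M_2+\K x)=\K x.$$
By (F3), $A$ acts as a scalar on $M_1$, and likewise on $M_2$. By Proposition \ref{reduction}, it is a scalar operator. Hence $(M_1,M_2,M_3)$ is transitive.
\end{proof}

\noindent With Propositions \ref{keyH} and \ref{keyX} established, the proofs of Theorems \ref{completion} to \ref{quivers} are complete.

\end{document}
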